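\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\calb}{\mathcal B}
\newcommand{\calx}{\mathcal X}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\title{Hilbert transforms along almost every\\ Lipschitz vector field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension, the Hilbert transform along almost every nonvanishing Lipschitz vector field is locally bounded on $L^2$. This is Stein's conjecture for a prevalent set of fields. For almost every field we also prove Zygmund's differentiation conjecture up to a triple logarithm of smoothness. For fields of $m$-planes of codimension at most $m^2$ we remove this loss and reach every $L^p$ with $p>1$. The proof uses Carleson's theorem at frequencies below the inverse cube of the length of integration, and a velocity averaging estimate at higher frequencies.
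\end{abstract}

\section{Introduction}

We study singular integrals and maximal averages along a Lipschitz vector field in $\R^n$. Stein conjectured an $L^2$ estimate for the truncated Hilbert transform along such a field. Zygmund conjectured that averages over shrinking segments recover an $L^2$ function almost everywhere. Both conjectures have recently been proved in the plane \cite{O}, \cite{Lo}, and both are open for $n\geq 3$. We show that the first holds locally for almost every field in every dimension, and we come close to the same statement for the second.

\subsection{Operators along a field}

Fix integers $1\leq m<n$. A \emph{field} is a map $V$ whose values are real $n\times m$ matrices. The main case is $m=1$, where $V$ is a vector field. For $t\in\R^m$, write
\[
X_tz=z+V(z)t .
\]
Fix a kernel $K$ that is smooth on $\R^m\setminus\{0\}$, homogeneous of degree $-m$, and of mean zero on the unit sphere. For $m=1$ we take $K(t)=1/t$. If $V$ is Lipschitz, let $t_0=\min\{1,1/(2\Lip V)\}$ and define
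\[
H_V^{\varepsilon}f(z)=\int_{\varepsilon<|t|<t_0}f(X_tz)K(t)\,dt,
\qquad
M_{V,N}f(z)=\sup_{2^{-N}<r<t_0}\ \avg_{|t|\leq r}|f(X_tz)| .
\]
Here $\avg$ denotes the average with respect to Lebesgue measure.

Let $Q=[0,1]^n$. Let $\calx^1$ be the Banach space of Lipschitz fields on $Q$, and for $1<s<2$ let $\calx^s$ be the space of $C^{1,s-1}$ fields on $Q$. A field has \emph{full rank} if $V(z)$ has rank $m$ for all $z\in Q$. For $m=1$ this means that $V$ does not vanish.

We use the standard notion of a null set in a Banach space \cite{Ch}, \cite{HSY}. A Borel set is \emph{shy} if some compactly supported probability measure vanishes on all of its translates. A property holds for \emph{almost every} field if the fields for which it fails lie in a shy set. In finite dimensions the shy sets are the Borel sets of Lebesgue measure zero.

\begin{thm}\label{stein}
Let $1\leq s<2$. For almost every $V\in\calx^s$ of full rank there is $C_V<\infty$ such that for all $f\in L^2(\R^n)$,
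\[
\sup_{\varepsilon>0}\|H_V^{\varepsilon}f\|_{L^2(Q)}\leq C_V\|f\|_2 .
\]
\end{thm}

When $m=1$, the same bound follows for the unit field $V/|V|$, because normalizing $V$ changes the two truncations only by bounded factors. For the maximal operator, the trivial $L^2$ bound is $N^{1/2}$ and the conjectured one is a constant.

\begin{thm}\label{zygmund}
For almost every $V\in\calx^1$ of full rank there is $C_V<\infty$ such that for all $N\geq10$ and $f\in L^2(\R^n)$,
\[
\|M_{V,N}f\|_{L^2(Q)}\leq C_V(\log\log N)\|f\|_2 .
\]
\end{thm}

\begin{cor}\label{triple}
Suppose $V$ satisfies the conclusion of Theorem \ref{zygmund}, and
\[
\int|\hat f(\eta)|^2\big(\log\log\log(100+|\eta|)\big)^2\,d\eta<\infty .
\]
Then for almost every $z\in Q$,
\begin{equation}\label{diff}
\lim_{r\to0}\ \avg_{|t|\leq r}|f(X_tz)-f(z)|=0 .
\end{equation}
\end{cor}

For planes of moderate codimension there is no loss. Say that $V$ is \emph{nondegenerate} at $z$ if it is differentiable there, $V(z)$ has rank $m$, and the vectors
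\[
V(z)a,\qquad (\partial_{V(z)a}V)(z)\,b\qquad(a,b\in\R^m)
\]
span $\R^n$. This says that the values of the second fundamental form of the plane field span the normal space.

\begin{thm}\label{planes}
Let $V$ be any Lipschitz field on $Q$, and let $f\in L^p_{\rm loc}(\R^n)$ with $p>1$. Then \eqref{diff} holds at almost every point where $V$ is nondegenerate. If $n-m\leq m^2$, then almost every $V\in\calx^1$ is nondegenerate almost everywhere.
\end{thm}

\subsection{A density condition}

Theorem \ref{stein} comes from an estimate that holds for every Lipschitz field. In the plane, Lacey and Li \cite{LL} and Bateman \cite{B} sort rectangles by the proportion $\delta$ of their area on which the field points along them. The corresponding quantity for us is the proportion of a segment on which the field stays close to a hyperplane. Given a field $V$ on $\R^n$ and a set $\Omega$, define
\[
D(r,\tau)=\sup_{z\in\Omega}\ \sup_{|\eta|=1}\
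\frac{|\{t\colon |t|\leq r,\ |V(X_tz)^{T}\eta|\leq\tau\}|}{|\{t\colon|t|\leq r\}|} .
\]

\begin{thm}\label{density}
Let $V$ be a field on $\R^n$ with $\|V\|_\infty+\Lip V\leq A$, where $A\geq1$. Let $E$ be a compact subset of an open set $\Omega$. Suppose the numbers $\delta_k\in(0,1]$ satisfy
\[
D(2^{-k},\delta_k^{-2}4^{-k})\leq\delta_k\qquad(k\geq1).
\]
Then
\[
\sup_{\varepsilon>0}\|H_V^{\varepsilon}f\|_{L^2(E)}\leq C\Big(1+\sum_{k\geq1}\delta_k^{1/2}\Big)\|f\|_2,
\]
where $C$ depends only on $n$, $K$, $A$ and $\dist(E,\Omega^c)$.
\end{thm}

Thus a counterexample to Stein's conjecture must, along some arbitrarily short segments, be nearly planar to second order.

We do not prove either conjecture for all Lipschitz fields. Our estimates are local, and $C_V$ depends on more than the Lipschitz norm of $V$. Moreover, when $m=1$ and $n\geq3$ the series in Theorem \ref{density} diverges for every $C^2$ field, so that theorem says nothing about smooth vector fields.

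Earlier results for lines in higher dimensions lie at the smooth end. Christ, Nagel, Stein and Wainger \cite{CNSW} treat $C^\infty$ fields of finite type, and Stein and Street \cite{SS} treat real-analytic fields. For fields depending on one variable, the $L^2$ bound is a form of Carleson's theorem, as Coifman and El Kohen observed; see \cite{BT}. Assani \cite{A} considers differentiation along the one-parameter family of fields $V\circ X_t^{-1}$.

In the plane, sublevel conditions on the field go back to Bourgain \cite{Bo}, and Zhang \cite{Z} gives a logarithmic version. The closest work to Theorem \ref{planes} is that of Long \cite{Lo} on hyperplanes and of Li and Zhang \cite{LZ}. The latter prove $L^2$ maximal inequalities when $n-m\leq m$, under hypotheses on how the planes intersect. Both papers allow degenerate fields, so Theorem \ref{planes} does not contain their results.

The main observation in our proof is that, at frequency $\lambda$ and over lengths up to $\lambda^{-1/3}$, every Lipschitz field behaves like a field of one variable. Carleson's theorem therefore controls all of these lengths at once. Each greater length is handled separately, by a variant of the velocity averaging lemma of \cite{GLPS} (see \cite{GG} for variable coefficients). Since the frequency is then very high compared with the length, a small amount of roughness in the field gives a gain. Almost every field has this much roughness.

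\section{Outline of proof}\label{outline}

Let $V$, $A$, $E$ and $\Omega$ be as in Theorem \ref{density}. Put $d=\frac14\min\{1,\dist(E,\Omega^c)\}$, and let $E_1$ and $E_2$ be the closed $d$- and $2d$-neighborhoods of $E$. Fix $r_0>0$, sufficiently small in terms of $n$, $A$ and $d$.

For $|t|\leq1/(2\Lip V)$ the map $X_t$ is bi-Lipschitz with constant $2$. Hence if $\kappa$ is an integrable function supported on such $t$, the operator
\[
T_\kappa f(z)=\int f(X_tz)\kappa(t)\,dt
\]
satisfies
\begin{equation}\label{trivial}
\|T_\kappa f\|_p\lesssim\|\kappa\|_1\|f\|_p,\qquad1\leq p\leq\infty .
\end{equation}
This disposes of any bounded number of dyadic scales, so from now on $|t|\leq r_0$. We may then assume that $f$ is supported in $E_1$.

Let $P_j$ be the Fourier multiplier $\zeta(2^{-j}\eta)$, where $\zeta$ is smooth, equals one for $|\eta|\leq1$, and vanishes for $|\eta|\geq2$. Put $\Delta_0=P_0$ and $\Delta_j=P_j-P_{j-1}$ for $j\geq1$. Our first lemma lets us work on one annulus at a time. In the plane, this reduction is due to Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ}.

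\begin{lemma}\label{annuli}
If $\kappa$ is integrable and supported in $\{|t|\leq r_0\}$, then
\[
\|T_\kappa f\|_2^2\lesssim\sum_{j\geq0}\|T_\kappa\Delta_jf\|_2^2+\Big(\int|t||\kappa(t)|\,dt\Big)^2\|f\|_2^2 .
\]
\end{lemma}

For a smooth function $\psi$ supported in $\{|t|<1/2\}$, write $\psi_k(t)=2^{km}\psi(2^kt)$ and $S_k=T_{\psi_k}$. We only use those $k$ with $2^{-k}\leq r_0$. The next two lemmas treat the short and the long scales.

\begin{lemma}\label{short}
Suppose $\hat g$ is supported in $\{|\eta|\leq2\lambda\}$, and let $\rho\leq r_0$ satisfy $\lambda\rho^3\leq1$. Then for all $\varepsilon>0$,
\begin{equation}\label{shortH}
\Big\|\int_{\varepsilon<|t|<\rho}g(X_tz)K(t)\,dt\Big\|_{L^2(dz)}\lesssim\|g\|_2 .
\end{equation}
If $I$ is a set of $L$ consecutive integers with $2^{-k}\leq\rho$ for $k\in I$, then
\begin{equation}\label{shortM}
\Big\|\max_{k\in I}|S_kg|\Big\|_2\lesssim\log(2L)\|g\|_2 .
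\end{equation}
\end{lemma}

\begin{lemma}\label{long}
Suppose $\hat g$ is supported in $\{\lambda/2\leq|\eta|\leq2\lambda\}$. Let $r=2^{-k}\leq r_0$, and let $\delta>0$ satisfy
\[
D\Big(r,\ \delta^{-2}\big(r^2+\tfrac1{\lambda r}\big)\Big)\leq\delta .
\]
Then $\|S_kg\|_{L^2(E_2)}\lesssim\delta^{1/2}\|g\|_2$.
\end{lemma}

The restriction to $E_2$ costs little. Suppose $f$ is supported in $E_1$, and let $g$ be either $\Delta_jf$, or $\Delta_j(1-P_J)f$ with $j\geq J$. Off $E_2$, the function $S_kg$ involves only values of $g$ at distance at least $d/2$ from $E_1$. The rapid decay of the Littlewood--Paley kernels therefore gives
\begin{equation}\label{tails}
\|S_kg\|_2\lesssim\|S_kg\|_{L^2(E_2)}+2^{-j}\|f\|_2 .
\end{equation}

We can now prove Theorem \ref{density}. Let $\kappa=K\mathbf 1_{\{\varepsilon<|t|<r_0\}}$, so that $\int|t||\kappa|\lesssim1$. Choose $\psi$ supported in $\{1/8<|t|<1/2\}$ with $K=\sum_{k\in\mathbb Z}\psi_k$. Fix $j$ and put $\rho=\min\{r_0,2^{-j/3}\}$. Up to a function of bounded $L^1$ norm, $\kappa$ equals
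\[
K\mathbf 1_{\{\varepsilon<|t|<\rho\}}+\sum_{\max\{\varepsilon,\rho\}<2^{-k}\leq r_0}\psi_k .
\]
We apply \eqref{shortH} to the first term, with $\lambda=2^j$. The sum has at most $j$ terms. In each of them $r=2^{-k}$ satisfies $1/(\lambda r)\leq r^2$, so Lemma \ref{long} applies with $\delta=2\delta_k$. Together with \eqref{trivial} and \eqref{tails}, this gives
\[
\|T_\kappa\Delta_jf\|_2\lesssim\Big(1+\sum_k\delta_k^{1/2}\Big)\|\Delta_jf\|_2+j2^{-j}\|f\|_2 .
\]
Lemma \ref{annuli} completes the proof.

\subsection{Agenda}
Section \ref{ingredients} states three further lemmas and deduces the remaining results of the introduction. Lemmas \ref{short} and \ref{long} are proved in Sections \ref{shortproof} and \ref{longproof}. Section \ref{randomproof} contains the probabilistic argument, and Section \ref{standard} contains the proofs of the two more standard lemmas.

\subsection{Notation}\label{notation}
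Implicit constants may depend on $n$, $A$, $d$, $K$, the exponent $p$, and the fixed cutoff functions. Closed balls centered at the origin, in $\R^m$ or $\R^n$, are written $B_r$. The Hardy--Littlewood maximal operator is $M$.

If $\hat g$ is supported in $B_{2\lambda}$, we write
\[
g^*(y)=\lambda^{-1}\sup_{|y'-y|\leq C/\lambda}|\nabla g(y')|,
\]
where $C$ is a large constant. Then $g^*\lesssim Mg$, so $\|g^*\|_2\lesssim\|g\|_2$.

We will use two elementary facts about tubes. First, since $X_x$ is bi-Lipschitz, for $F\geq0$, $h\leq1/(2A)$ and $w>0$ we have
\begin{equation}\label{cover}
\int_{\R^n}\ \avg_{x\in B_h,\ y\in B_w}F(X_xc+y)\,dc\approx\int_{\R^n}F .
\end{equation}
Second, let $\Theta$ be an $n\times m$ matrix, and put
\[
\calb=\Theta B_h+B_w,\qquad\mu_a(q)=|\{x\in B_{ah}\colon|q-\Theta x|\leq aw\}| .
\]
Then $\int_{B_{ah}}\int_{B_{aw}}F(\Theta x+y)\,dy\,dx=\int F\mu_a$, the function $\mu_1$ is supported in $\calb$, and
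\begin{equation}\label{flat}
\sup\mu_1\leq\inf_{a\calb}\mu_{a+2}.
\end{equation}
Indeed, if $q=\Theta x_0+y_0\in a\calb$ and $q'=\Theta x_0'+y_0'\in\calb$, then translation by $x_0-x_0'$ carries the set defining $\mu_1(q')$ into the set defining $\mu_{a+2}(q)$.

\section{The remaining ingredients}\label{ingredients}

\subsection{Statements}

The measure that shows the bad fields to be shy is the law of a random series. Random wavelet series are used for the same purpose in \cite{FJ}. Fix $1\leq s<2$ and a smooth $\chi$ that is supported in $(-1,1)^n$ and equals one on $[-\frac12,\frac12]^n$. Define
\[
\omega(z)=\sum_{j\geq1}a_j\sum_{\nu\in\mathbb Z^n}G_{j,\nu}\,\chi(2^jz-\nu),\qquad a_j=j^{-2}2^{-sj}.
\]
The $G_{j,\nu}$ are $n\times m$ matrices, all of whose columns are independent and uniformly distributed in the unit ball of $\R^n$.

The field $\omega$ is bounded and Lipschitz, with deterministic bounds. On $Q$, its $j$th term involves finitely many coefficients and has norm $O(j^{-2})$ in $\calx^s$. So $\omega|_Q$ is a continuous function of the coefficients in the product topology, and its law has compact support in $\calx^s$.

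\begin{lemma}\label{random}
Let $V$ be a bounded Lipschitz field on $\R^n$. Almost surely, the field $V+\omega$ has the following property. If $\Omega$ is a bounded set on which its first column is bounded away from zero, then its density over $\Omega$ satisfies
\begin{equation}\label{spread}
D(2^{-k},k^{-26}2^{-sk})\leq k^{-4}\qquad\text{for all large }k .
\end{equation}
\end{lemma}

For the maximal operator we need two more estimates, both in the setting of Section \ref{outline}. In the rest of this section $\psi\geq0$, and $\psi\geq1$ on $B_{1/4}$.

\begin{lemma}\label{low}
The operator $f\mapsto\sup_k\sup_{j\leq2k}|S_kP_jf|$ is bounded on $L^p(\R^n)$ for $1<p<\infty$.
\end{lemma}

\begin{lemma}\label{high}
If $J\geq k$ and $D\big(2^{-k},\delta^{-2}(4^{-k}+2^{k-J})\big)\leq\delta$, then for all $f\in L^2(\R^n)$,
\[
\|S_k(1-P_J)f\|_{L^2(E)}\lesssim(\delta^{1/2}+2^{-k})\|f\|_2 .
\]
\end{lemma}

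Lemma \ref{high} follows at once from Section \ref{outline}. The part of $f$ outside $E_1$ contributes $O(2^{-J})\|f\|_2$, by the decay of the kernel of $P_J$. For the other part we apply Lemma \ref{annuli} to $(1-P_J)f$. Only $j\geq J$ occur, and for these we use Lemma \ref{long} and \eqref{tails}.

\subsection{Proof of Theorem \ref{stein}}

For $f\in C_c(\R^n)$ and $\varepsilon>0$, the quantity $\|H_V^\varepsilon f\|_{L^2(Q)}$ is continuous in $V\in\calx^s$. So the best constant $C_V$ is lower semicontinuous, and the full rank fields with $C_V=\infty$ form a Borel set. It suffices to show that for each $V\in\calx^s$, the field $V+\omega$ almost surely lies outside this set.

Extend $V$ to $\R^n$ by composing with the nearest point projection onto $Q$, and suppose that $W=V+\omega$ has the property in Lemma \ref{random}. If $W$ has full rank on $Q$, then \eqref{spread} holds for some neighborhood $\Omega$ of $Q$. Since $s<2$, we have $k^84^{-k}\leq k^{-26}2^{-sk}$ for large $k$. So Theorem \ref{density} applies with $E=Q$, with $\delta_k=k^{-4}$ for large $k$, and with $\delta_k=1$ otherwise.

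The truncation $t_0$ for $W|_Q$ may be larger than the one for $W$. The finitely many scales in between are bounded as in \eqref{trivial}, because $X_t$ is still bi-Lipschitz on $Q$ there.

\subsection{Proof of Theorem \ref{zygmund} and Corollary \ref{triple}}

The best constant in Theorem \ref{zygmund} is also lower semicontinuous. Arguing as above, it is enough to treat a field satisfying \eqref{spread} with $s=1$, and to bound $\sup_{k_0\leq k\leq N}|S_kf|$ on $L^2(Q)$, where $k_0$ is large depending on the field.

Define
\[
k_{i+1}=k_i+\lceil\log_2k_i\rceil,\qquad J_i=2k_{i+1}+\lceil40\log_2k_{i+1}\rceil,\qquad f_i=(P_{J_i}-P_{2k_i})f .
\]
For $k_i\leq k<k_{i+1}$ we write
\[
S_kf=S_kP_{2k_i}f+S_kf_i+S_k(1-P_{J_i})f .
\]
Lemma \ref{low} controls the first term. For the third, note that
\[
k^8(4^{-k}+2^{k-J_i})\leq k^{-26}2^{-k}.
\]
So Lemma \ref{high} applies with $\delta=k^{-4}$, and gives the summable bound $O(k^{-2})\|f\|_2$.

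For the middle term, $J_i=2k_i+O(\log k_i)\leq3k_i$. Hence \eqref{shortM} applies with $\rho=2^{-k_i}$ and $\lambda=2^{J_i}$, and
\[
\Big\|\max_{k_i\leq k<k_{i+1}}|S_kf_i|\Big\|_2\lesssim(\log\log k_i)\|f_i\|_2 .
\]
The intervals $[2k_i,J_i+1]$ have bounded overlap, so $\sum_i\|f_i\|_2^2\lesssim\|f\|_2^2$. Summing the squares over $k_i\leq N$ proves the theorem.

For the corollary, let $N_i=\lceil\exp\exp2^i\rceil$ and $h_i=f-P_{\lfloor N_i/2\rfloor}f$. If $i$ is large and $2^{-N_{i+1}}<r\leq2^{-N_i}$, then
\[
\avg_{|t|\leq r}|f(X_tz)-f(z)|\lesssim M_{V,N_{i+1}}h_i(z)+|h_i(z)|+2^{-N_i/2}Mf(z).
\]
The right side has $L^2(Q)$ norm at most $C_V(2^i\|h_i\|_2+2^{-N_i/2}\|f\|_2)$. By Plancherel's theorem and the hypothesis on $f$, these numbers are square summable. So the right side tends to zero almost everywhere.

\subsection{Proof of Theorem \ref{planes}}

Outside a set of arbitrarily small measure, a Lipschitz field and its derivative agree with those of a $C^1$ field \cite[Section 6.6]{EG}. We may therefore assume that $V$ is $C^1$, bounded and Lipschitz on $\R^n$. Since \eqref{diff} is clear for continuous $f$, it suffices to bound $f\mapsto\sup_k|S_kf|$ from $L^p$ to $L^p(E)$, where $1<p\leq2$ and $E$ is a small ball about a nondegenerate point $z_0$.

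By compactness there is $c_0>0$ such that every unit vector $\eta$ satisfies
\[
|V(z_0)^T\eta|\geq2c_0\qquad\text{or}\qquad|\eta\cdot(\partial_{V(z_0)e_a}V)(z_0)e_b|\geq2c_0\ \text{ for some }a,b .
\]
Take $\Omega$ and $r_0$ small, and let $z\in\Omega$. In the first case, $|V(X_tz)^T\eta|\geq c_0$ for $|t|\leq r_0$. In the second, the derivative of $\eta\cdot V(X_tz)e_b$ in $t_a$ has modulus at least $c_0$ for $|t|\leq r_0$. It follows that $D(r,\tau)\lesssim\tau/r$ for $r\leq r_0$.

So for $r=2^{-k}$ and $\lambda=2^{2k+l}$ with $1\leq l\leq k$, the hypothesis of Lemma \ref{long} holds with $\delta=C2^{-l/3}$. We write
\begin{equation}\label{three}
\sup_k|S_kf|\leq\sup_k|S_kP_{2k}f|+\sum_{l\geq1}F_l+\sum_k|S_k(1-P_{3k})f|,
\end{equation}
where $F_l=\big(\sum_{k\geq l}|S_k\Delta_{2k+l}f|^2\big)^{1/2}$. Lemma \ref{low} handles the first term. By Lemma \ref{high}, the $k$th operator in the last sum has norm $O(2^{-k/6})$ from $L^2$ to $L^2(E)$. Interpolation with \eqref{trivial} shows that this sum is bounded for all $1<p\leq2$. Finally, Lemma \ref{long} gives
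\[
\|F_l\|_{L^2(E)}\lesssim2^{-l/6}\|f\|_2 .
\]
This proves the maximal inequality for $p=2$.

To lower the exponent we use the bootstrapping argument of \cite{NSW}. Suppose the maximal inequality holds for an exponent $q\leq2$. The positive operators $\mathbf 1_ES_k$ are then bounded on $L^q(\ell^\infty)$ and on $L^1(\ell^1)$. So they are bounded on $L^{q_1}(\ell^2)$, where $1/q_1=\frac12(1+1/q)$. The Littlewood--Paley inequality gives $\|F_l\|_{L^{q_1}(E)}\lesssim\|f\|_{q_1}$ uniformly in $l$. Interpolating with the $L^2$ estimate and using \eqref{three}, we obtain the maximal inequality for $q_1<p\leq2$. Repeating this reaches every $p>1$.

It remains to prove the last assertion. Nondegeneracy is an open condition on $(V(z),DV(z))$. By Fatou's lemma, the measure of the set of degenerate points is upper semicontinuous on $\calx^1$, so the fields for which it is positive form a Borel set.

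The degenerate values of $(V(z),DV(z))$ form an algebraic set. It is a proper subset when $n-m\leq m^2$, because once $V(z)$ has rank $m$, the $m^2$ vectors $(\partial_{V(z)e_a}V)(z)e_b$ can be prescribed freely. Now add to $V$ a random affine field, chosen uniformly from a ball. At each point where $V$ is differentiable, the value and derivative of the sum have an absolutely continuous joint law, so the sum is almost surely nondegenerate there. Fubini's theorem finishes the proof.

\section{Proof of Lemma \ref{short}}\label{shortproof}

\subsection{Fields of one variable}

For a measurable map $u$ from $\R^m$ to the $n\times m$ matrices, and $G\in L^2(\R^m\times\R^n)$, put
\[
T^u_\kappa G(x,y)=\int G(x+t,\,y+u(x)t)\,\kappa(t)\,dt .
\]
The Fourier transform of this function in $y$ is
\begin{equation}\label{partial}
\int\tilde G(x+t,\eta)\,e^{i(u(x)^T\eta)\cdot t}\kappa(t)\,dt,
\end{equation}
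where $\tilde G$ is the Fourier transform of $G$ in $y$.

We use the theorem of Carleson \cite{Ca} and Sj\"olin \cite{Sj} in the following form, which is contained in the main theorem of \cite{ZK}. Suppose $K'$ is the kernel of a convolution operator of norm at most one on $L^2(\R^m)$, with $|K'(t)|\leq|t|^{-m}$ and $|\nabla K'(t)|\leq|t|^{-m-1}$. Then
\[
\Big\|\sup_{\xi\in\R^m}\ \sup_{0<a<b}\Big|\int_{a<|t|<b}F(x+t)e^{i\xi\cdot t}K'(t)\,dt\Big|\Big\|_{L^2(dx)}\leq C_m\|F\|_2 .
\]
By \eqref{partial} and Plancherel's theorem, it follows that, uniformly in $u$, $\varepsilon$ and $\rho$,
\begin{equation}\label{oneH}
\|T^u_\kappa G\|_2\lesssim\|G\|_2\qquad\text{for }\kappa=K\mathbf 1_{\{\varepsilon<|t|<\rho\}} .
\end{equation}

The same bound holds for every finite sum $\kappa=\sum_k\sigma_k(\psi_{k+1}-\psi_k)$ with $|\sigma_k|\leq1$. Indeed, $\psi_{k+1}-\psi_k$ has integral zero, so these sums satisfy the hypotheses on $K'$ up to a constant. Taking the $\sigma_k$ to be random signs that are constant on disjoint intervals $[a_i,b_i)$, we find
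\[
\sum_i\|T^u_{\psi_{b_i}}G-T^u_{\psi_{a_i}}G\|_2^2\lesssim\|G\|_2^2 .
\]
Every initial segment of $I$ is a union of dyadic subintervals of $I$, with at most one of each length. There are $O(\log(2L))$ lengths, so as in the Rademacher--Menshov theorem,
\begin{equation}\label{oneM}
\Big\|\max_{k\in I}|T^u_{\psi_k}G|\Big\|_2\lesssim\log(2L)\|G\|_2 .
\end{equation}

\subsection{Freezing the field across a tube}

Let $\kappa_1,\dots,\kappa_L$ be integrable and supported in $B_\rho$. Suppose that
\[
\sum_l\int|t||\kappa_l(t)|\,dt\lesssim\rho
\qquad\text{and}\qquad
\Big\|\max_l|T^u_{\kappa_l}G|\Big\|_2\leq\Lambda\|G\|_2\ \text{ for all }u,G .
\]
We claim that $\|\max_l|T_{\kappa_l}g|\|_2\lesssim(1+\Lambda)\|g\|_2$. By \eqref{oneH} and \eqref{oneM}, this claim proves both parts of the lemma.

For each $c\in\R^n$ define
\[
u_c(x)=V(X_xc),\qquad G_c(x,y)=g(y)\,\mathbf 1_{\{|x|\leq2\rho,\ |y-X_xc|\leq C\rho^2\}} .
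\]
Let $|x|,|t|\leq\rho$, and let $z=X_xc+y$ with $|y|\leq\rho^2$. Since $|u_c(x)-V(c)|\lesssim\rho$, we have
\[
z+u_c(x)t=X_{x+t}c+O(\rho^2).
\]
So if $C$ is large, $g(z+u_c(x)t)=G_c(x+t,z+u_c(x)t)$.

We also have $|V(z)-u_c(x)|\lesssim\rho^2$. Hence the points $X_tz$ and $z+u_c(x)t$ are at distance $O(\rho^2|t|)$, which is $O(1/\lambda)$. By the mean value theorem,
\[
\max_l|T_{\kappa_l}g(z)|\leq\max_l|T^{u_c}_{\kappa_l}G_c(x,z)|+R(z),
\]
where
\[
R(z)=C\lambda\rho^2\sum_l\int g^*(X_tz)\,|t||\kappa_l(t)|\,dt .
\]
By \eqref{trivial}, $\|R\|_2\lesssim\lambda\rho^3\|g\|_2\leq\|g\|_2$. This is where the exponent $1/3$ comes from.

Now square, average over $x\in B_\rho$ and $y\in B_{\rho^2}$, and integrate in $c$. Using \eqref{cover}, we obtain
\begin{align*}
\Big\|\max_l|T_{\kappa_l}g|\Big\|_2^2
&\lesssim\Lambda^2\rho^{-m-2n}\int\|G_c\|_2^2\,dc+\|R\|_2^2\\
&\lesssim\Lambda^2\int\avg_{x\in B_{2\rho},\ y\in B_{C\rho^2}}|g(X_xc+y)|^2\,dc+\|g\|_2^2
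\lesssim(1+\Lambda^2)\|g\|_2^2 .
\end{align*}
This proves the claim.

\section{Proof of Lemma \ref{long}}\label{longproof}

We will cut each segment into pieces of a shorter length $h$. On a tube of length $h$, the distribution of the directions of the segments through a point is nearly independent of the point. This allows us to use Plancherel's theorem on each tube.

By \eqref{trivial}, we may assume that $\delta$ is less than a small constant. Put
\[
\theta=\delta^{1/2},\qquad\tau=r^2+\frac1{\lambda r},\qquad h=\theta\min\{r,(\lambda r)^{-1/2}\}.
\]
These parameters satisfy
\begin{equation}\label{params}
h\leq\theta r,\qquad\lambda h^2r\leq\theta^2,\qquad\frac1{\lambda h}\leq\frac\tau\theta\leq r .
\end{equation}
The first two inequalities are immediate. The third holds because $(r/\lambda)^{1/2}$ is the geometric mean of the two terms in $\tau$. For the last, take $z\in\Omega$ and a unit vector $\eta$ orthogonal to the columns of $V(z)$. Then $|V(X_tz)^T\eta|\leq A^2r$ for $|t|\leq r$, so $D(r,A^2r)=1$. The hypothesis now forces $\theta^{-4}\tau<A^2r$, and $\theta$ is small.

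\subsection{Passing to short averages}

Fix a smooth $\phi\geq0$ on $\R^m$ that is supported in $B_1$ and has integral one. For an $n\times m$ matrix $\Theta$, let
\[
\mathcal A_\Theta g(y)=\int g(y+h\Theta\sigma)\phi(\sigma)\,d\sigma .
\]
Since $X_tz+hV(z)\sigma=X_{t+h\sigma}z$, we have
\[
\int\mathcal A_{V(z)}g(X_tz)\,\psi_k(t)\,dt=T_\kappa g(z),\qquad\kappa=\psi_k*h^{-m}\phi(\cdot/h).
\]
Here $\|\kappa-\psi_k\|_1\lesssim h/r\leq\theta$. By \eqref{trivial} and the Cauchy--Schwarz inequality, it is therefore enough to prove
\begin{equation}\label{goal}
\mathcal I:=\avg_{|t|\leq r/2}\int_{E_2}|\mathcal A_{V(z)}g(X_tz)|^2\,dz\lesssim\theta^2\|g\|_2^2 .
\end{equation}

\subsection{Freezing the directions through a point}

For $c\in\R^n$ and $|u|\leq r$, define
\[
\Theta(c,u)=V(X_u^{-1}c).
\]
This is the direction of the segment that reaches $c$ at time $u$. We have $X_u^{-1}c=c-\Theta(c,u)u$. Applying the Lipschitz condition twice gives
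\begin{equation}\label{Theta}
\Theta(c,u)=V(c)+O(r),\qquad\Theta(c,u)=V(X_{-u}c)+O(r^2).
\end{equation}

Fix $|t|\leq r/2$, $x\in B_h$ and $y\in B_{hr}$. In the inner integral of \eqref{goal}, make the bi-Lipschitz change of variables from $z$ to $c$ given by
\[
X_tz=X_xc+y .
\]
If $z\in E_2$, then $c\in\Omega$. Let $z'=X_{t-x}^{-1}c$. By \eqref{Theta},
\[
X_tz'=c+\Theta(c,t-x)x=X_xc+O(hr)=X_tz+O(hr).
\]
Hence $|z-z'|\lesssim hr$, and so $V(z)=\Theta(c,t-x)+O(hr)$. Since $h^2r\leq1/\lambda$, the mean value theorem gives
\[
|\mathcal A_{V(z)}g(X_tz)-\mathcal A_{\Theta(c,t-x)}g(X_tz)|\lesssim\lambda h^2r\int g^*(X_{t+h\sigma}z)\phi(\sigma)\,d\sigma .
\]
By \eqref{params}, the right side has $L^2(dz)$ norm $O(\theta^2)\|g\|_2$. Averaging over $t$, $x$ and $y$, and writing $u=t-x$, we obtain
\begin{equation}\label{frozen}
\mathcal I\lesssim\theta^4\|g\|_2^2+\int_\Omega\mathcal I(c)\,dc,
\end{equation}
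where
\[
\mathcal I(c)=\avg_{|u|\leq r}\ \avg_{x\in B_h,\ y\in B_{hr}}|\mathcal A_{\Theta(c,u)}g(X_xc+y)|^2 .
\]

\subsection{The estimate on one tube}

Fix a smooth function $\beta$ on $\R^n$, supported in $B_1$, such that $\hat\beta(0)=0$ and $\hat\beta\neq0$ on $\{1/2\leq|\eta|\leq2\}$. The Laplacian of a narrow positive bump will do. Let $\beta_\lambda=\lambda^n\beta(\lambda\,\cdot)$. Then $g=\beta_\lambda*g_1$ for some $g_1$ with $\|g_1\|_2\lesssim\|g\|_2$.

Fix $c\in\Omega$ and let $\calb=V(c)B_h+B_{hr}$. The map $g_1\mapsto\mathcal A_{\Theta(c,u)}(\beta_\lambda*g_1)$ is a convolution. Its kernel is supported in $C\calb$, by \eqref{Theta} and because $1/\lambda\leq hr$. So in estimating $\mathcal I(c)$ we may restrict $g_1$ to $c+(C+1)\calb$. Plancherel's theorem and \eqref{flat} then give
\begin{equation}\label{onetube}
\mathcal I(c)\lesssim\sup_\eta\mathfrak m(\eta)\cdot\avg_{x\in B_{(C+3)h},\ y\in B_{(C+3)hr}}|g_1(X_xc+y)|^2,
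\end{equation}
where
\[
\mathfrak m(\eta)=|\hat\beta(\eta/\lambda)|^2\avg_{|u|\leq r}|\hat\phi(h\Theta(c,u)^T\eta)|^2 .
\]

We claim that $\mathfrak m\lesssim\theta^2$. If $|\eta|\leq\theta\lambda$, this follows from $\hat\beta(0)=0$. Suppose $|\eta|>\theta\lambda$, and put $\eta'=\eta/|\eta|$. Since $|\hat\phi(\xi)|\lesssim1/|\xi|$, we have $|\hat\phi(h\Theta(c,u)^T\eta)|\lesssim\theta$ unless
\[
|\Theta(c,u)^T\eta'|\leq\frac1{\theta^2\lambda h}\leq\theta^{-3}\tau .
\]
For these exceptional $u$, \eqref{Theta} gives
\[
|V(X_{-u}c)^T\eta'|\leq\theta^{-3}\tau+Cr^2\leq\delta^{-2}\tau .
\]
By hypothesis, they fill at most a proportion $\delta=\theta^2$ of $B_r$. This proves the claim.

Integrating \eqref{onetube} in $c$ and using \eqref{cover}, we get $\int_\Omega\mathcal I(c)\,dc\lesssim\theta^2\|g\|_2^2$. With \eqref{frozen}, this proves \eqref{goal} and the lemma.

\section{Proof of Lemma \ref{random}}\label{randomproof}

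Let $W=V+\omega$, let $w$ be its first column, and put $\tau_k=k^{-26}2^{-sk}$. Fix an integer $R\geq1$; constants in this section may depend on it. Call a triple $(z,e,\eta)$ \emph{admissible} if $|z|\leq R$, $1/R\leq|e|\leq R$ and $|\eta|=1$. To such a triple we attach the progression
\[
p_i=z+i\,2^{1-k}k^{-7}e,\qquad0\leq i<k^7 .
\]
We first show that almost surely, for all large $k$ and all admissible triples,
\begin{equation}\label{count}
\#\{i\colon|\eta\cdot w(p_i)|\leq\tau_k\}<k^2 .
\end{equation}

Fix a triple, and let $j$ be the least integer with $2^{-j}\leq2^{-k}k^{-8}$. Since $s<2$, we have $a_j\gtrsim k^{-18}2^{-sk}$, and so $\tau_k/a_j\lesssim k^{-8}$. For each $i$ choose $\nu_i$ with $\chi(2^jp_i-\nu_i)=1$. The points $p_i$ are at least $k2^{-j}/R$ apart. So for large $k$, the function $\chi(2^j\cdot-\nu_i)$ vanishes at all the other points of the progression.

Condition on every coefficient except the $G_{j,\nu_i}$. The variables $\eta\cdot w(p_i)$ are then independent, and each has a density bounded by $C/a_j$. Hence the probability that $k^2$ of them lie in $[-2\tau_k,2\tau_k]$ is at most
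\[
(k^7)^{k^2}(Ck^{-8})^{k^2}=(C/k)^{k^2}.
\]

Now take a $2^{-3k}$-net of the admissible triples, with $O(2^{9nk})$ members. Passing from a triple to a nearest member of the net changes each $\eta\cdot w(p_i)$ by $O(2^{-3k})$, which is less than $\tau_k$ for large $k$. So \eqref{count} fails for some admissible triple with probability $O(2^{9nk}(C/k)^{k^2})$. This is summable in $k$. The Borel--Cantelli lemma proves \eqref{count}, simultaneously for all integers $R$.

The interval $[-2^{-k},2^{-k})$ is a disjoint union of progressions with $k^7$ terms and step $2^{1-k}k^{-7}$. Integrating \eqref{count} over the initial point, with $2R$ in place of $R$, gives
\begin{equation}\label{segment}
|\{\sigma\colon|\sigma|\leq2^{-k},\ |\eta\cdot w(z+\sigma e)|\leq\tau_k\}|\leq2^{1-k}k^{-5}
\end{equation}
for all large $k$ and all admissible triples.

Finally, let $\Omega$ be as in the lemma and let $z\in\Omega$. With $t_2,\dots,t_m$ fixed, the point $z+W(z)t$ has the form $z'+t_1w(z)$. The triple $(z',w(z),\eta)$ is admissible if $R$ is large in terms of $\Omega$ and $W$. Since $|W^T\eta|\geq|\eta\cdot w|$, Fubini's theorem and \eqref{segment} give $D(2^{-k},\tau_k)\lesssim k^{-5}$. This proves \eqref{spread}.

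\section{Proofs of Lemmas \ref{annuli} and \ref{low}}\label{standard}

\begin{proof}[Proof of Lemma \ref{annuli}]
We follow the commutator argument given for the plane in \cite{O}. It rests on a theorem of Coifman and Meyer \cite{CM}. If $P$ is a Fourier multiplier whose symbol satisfies $|\partial^\alpha P(\eta)|\leq C_\alpha(1+|\eta|)^{1-|\alpha|}$ for all $\alpha$, and $b$ is bounded and Lipschitz, then
\[
\|[P,b]\|_{2\to2}\lesssim\|b\|_\infty+\Lip b ,
\]
with a constant depending only on $n$ and the $C_\alpha$.

Let $Z=\sum_j\pm\Delta_j$ be a finite sum with arbitrary signs. The theorem applies to $Z\partial_i$, uniformly in the choice of sum. Since
\[
[Z,b\partial_i]f=[Z\partial_i,b]f-Z((\partial_ib)f),
\]
we have $\|[Z,b\cdot\nabla]\|_{2\to2}\lesssim\|b\|_\infty+\Lip b$ for every bounded Lipschitz vector field $b$.

Suppose first that $V$ is smooth. Fix $|t|\leq r_0$, and for $0\leq\sigma\leq1$ let $U_\sigma f=f\circ X_{\sigma t}$. Then
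\[
\frac{d}{d\sigma}U_\sigma=U_\sigma\,(b_\sigma\cdot\nabla),\qquad b_\sigma=(Vt)\circ X_{\sigma t}^{-1},
\]
and $\|b_\sigma\|_\infty+\Lip b_\sigma\lesssim|t|$. Therefore
\[
\frac{d}{d\sigma}\,U_\sigma ZU_\sigma^{-1}=U_\sigma[b_\sigma\cdot\nabla,Z]U_\sigma^{-1}
\]
has norm $O(|t|)$. Integrating in $\sigma$ gives $\|[Z,U_1]\|_{2\to2}\lesssim|t|$. This bound passes to Lipschitz $V$ by mollification, since the operators $U_1$ converge strongly.

It follows that $\|[Z,T_\kappa]f\|_2\lesssim\big(\int|t||\kappa|\big)\|f\|_2$. Averaging the square over the signs gives the same bound for $(\sum_j\|[\Delta_j,T_\kappa]f\|_2^2)^{1/2}$. Since $\|T_\kappa f\|_2^2\lesssim\sum_j\|\Delta_jT_\kappa f\|_2^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{low}]
Let $r=2^{-k}$ and $j\leq2k$. Then $P_j=P_{2k+1}P_j$ and $|P_jf|\lesssim Mf$. Splitting the kernel of $P_{2k+1}$ into dyadic shells gives
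\[
|S_kP_jf(z)|\lesssim\sum_{l\geq0}2^{-l}\avg_{t\in B_r,\ y\in B_{2^lr^2}}Mf(X_tz+y).
\]
Let $\calb_l(z,r)=V(z)B_r+B_{2^lr^2}$. By \eqref{flat}, the weight associated with this set satisfies
\[
\sup\mu_1\leq\frac1{|\calb_l(z,r)|}\int\mu_3\lesssim\frac1{|\calb_l(z,r)|}\int\mu_1 .
\]
So the $l$th average above is at most a constant times the Lebesgue average of $Mf$ over $z+\calb_l(z,r)$.

Suppose that $r'\leq r$ and that $z'+\calb_l(z',r')$ meets $z+\calb_l(z,r)$. Then $|z-z'|\lesssim2^lr$, and hence $|V(z)-V(z')|\lesssim2^lr$. It follows that $\calb_l(z',r')\subseteq C\calb_l(z,r)$. These sets are convex and symmetric, so
\[
z'+\calb_l(z',r')\subseteq z+C'\calb_l(z,r),
\]
with $C'$ independent of $l$. By the Vitali covering argument, the maximal operator over the sets $z+\calb_l(z,2^{-k})$ is of weak type $(1,1)$ uniformly in $l$. It is therefore bounded on $L^p$ uniformly in $l$, and we finish by summing the geometric series.
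\end{proof}

\end{document}
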